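\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Hat}{H_{\rm at}}
\newcommand{\Eat}{E_{\rm at}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inn}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
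\numberwithin{equation}{section}

\begin{document}
\title{On the Lamb shift in non-relativistic qed for all values of the coupling constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a spinless electron which is minimally coupled to the quantized radiation field and bound by a Coulomb potential of strength $\zeta$. The coupling constant and the ultraviolet cutoff are arbitrary, and there is no infrared regularization. We determine the ground state energy, and the positions and widths of the excited levels, up to an error $o(\zeta^4)$. The result is Bethe's formula for the Lamb shift and Einstein's formula for the rate of spontaneous emission, with the exact renormalized mass of the free electron in place of the bare mass. Beyond these formulas the levels contain two constants, which depend neither on the level nor on the potential. The proof combines positivity of the path measure with analytic perturbation theory on a sequence of infrared scales.
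\end{abstract}

\section{Introduction}

Non-relativistic quantum electrodynamics (qed) couples electrons obeying the Schr\"odinger equation minimally to the quantized transversal radiation field. The model goes back to Pauli and Fierz \cite{PF}; see \cite{Sp04} for a mathematical account. With an ultraviolet cutoff it is well defined for every value of its coupling constant, the fine structure constant $\alpha$.

The best known calculation in this model is Bethe's explanation \cite{Be} of the level shift observed by Lamb and Retherford \cite{LR}. Let $\zeta=Z\alpha$ be the strength of the Coulomb potential of a nucleus with charge number $Z$. Bethe expanded to first order in $\alpha$, absorbed the self-energy of the free electron into its mass $m$, and found that the level with quantum numbers $n,l$ moves by
\begin{equation}\label{bethe}
\frac{4\alpha m\zeta^4}{3\pi n^3}\Big(\delta_{l0}\log\frac{2\Lambda}{m\zeta^2}-\log k_0(n,l)\Big).
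\end{equation}
Here $\Lambda$ is the cutoff and $\log k_0(n,l)$ is the Bethe logarithm. Behind this calculation stands the expectation that a weakly bound electron is a Schr\"odinger particle with the renormalized mass, and that \eqref{bethe} is what the field does in addition. This is a statement about small $\zeta$. It makes sense for any $\alpha$.

The rigorous expansions known to us require small coupling. Hainzl and Seiringer \cite{HaS} computed the mass renormalized ground state energy to first order in $\alpha$ and recovered Bethe's formula for small $\zeta$. Barbaroux, Chen, Vougalter and Vugalter \cite{BCVV} expanded the binding energy of hydrogen through the order $\alpha^5\log\alpha^{-1}$. Expansions to all orders were obtained in \cite{BFP}, and convergent ones in \cite{HH11}. Hasler and Lejsek \cite{HL}, whose paper is our starting point and who name the Lamb shift as a motivation, proved that the ground state is jointly analytic in a small coupling constant, in dilations and in phase transformations, and that it decays exponentially. Excited levels were studied at small coupling by complex dilations in \cite{BFS,Si,HHH,AFFS}.

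The renormalized mass was constructed for small $\alpha$ in \cite{Ch,BCFS,FP}, and it was shown in \cite{BCFFS} that it then governs the motion in slowly varying potentials. For arbitrary $\alpha$, Hasler and Siebert \cite{HSi} proved that the free electron has a ground state at zero momentum. Lieb and Loss \cite{LL} defined a renormalized mass through the binding energy. For the polaron, which has a spectral gap, Lieb and Seiringer \cite{LS} proved that a definition of this kind agrees with the definition through the dispersion relation.

In this paper we fix an arbitrary $\alpha>0$ and an arbitrary cutoff, and we expand in $\zeta$. Theorem \ref{thm:main0} gives the ground state energy up to $o(\zeta^4)$. Theorem \ref{thm:main1} shows that every excited level has a Breit--Wigner shape and obeys an exponential decay law, and it gives the position and the width to the same precision. The term of order $\zeta^2$ is the Bohr level for the exact renormalized mass $m$, so the two definitions of the mass agree. The term of order $\zeta^4$ is Bethe's. Once they are expressed through $m$, the coefficient of $\log\zeta$, the Bethe logarithm and the line width have no corrections of higher order in $\alpha$, and they do not depend on the cutoff. We know of no earlier result on the Lamb shift or on line widths in this model which allows arbitrary coupling.

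Let us describe the proof. There is no small coupling constant, so smallness has to come from the softness of the photons. The diamagnetic inequality shows that photons of energy below $\sigma$ are a perturbation of relative size $\sigma^{1/2}$. We use this to follow the free electron through dyadic infrared scales, as in Pizzo's iteration \cite{Pi}. The iteration is started by a compactness argument of the type used in \cite{GLL,HSi}, together with Hiroshima's positivity theorems \cite{Hi00,Hi07}. The bound electron is then treated by splitting the photons at an energy slightly above $\zeta^2$. The photons above it follow the electron adiabatically and smear out its position, which is Welton's picture of the Lamb shift \cite{We}. The photons below it are weakly coupled, and we treat them in the spirit of the weak coupling limit \cite{Da}. The splitting energy cancels between the two contributions.

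We treat one electron without spin, since we use positivity. The cutoff is fixed and our error bounds are not uniform in it; for the dependence of $m$ on the cutoff see \cite{Fu}.

Section \ref{sec:model} contains the model and the results. The proof is outlined in Section \ref{sec:outline} and occupies the rest of the paper.

\section{Model and Statement of Results}\label{sec:model}

We use units in which $\hbar$, the speed of light and the bare mass of the electron equal one. Let $\FF$ be the bosonic Fock space over $L^2(\R^3\times\mathbb Z_2)$, with vacuum $\Omega$ and creation and annihilation operators $a^*(k)$, $a(k)$. The variable $k$ includes the polarization index, and $\int dk$ includes the sum over it. The field energy, the field momentum and the photon number are
\[
\Hf=\int |k|\,a^*(k)a(k)\,dk,\qquad \Pf=\int k\,a^*(k)a(k)\,dk,\qquad N=\int a^*(k)a(k)\,dk .
\]
Let $\varepsilon(k)\in\R^3$ be the usual transversal polarization vectors, chosen measurable and independent of $|k|$. For $\alpha>0$ we set
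\[
g(k)=\sqrt{4\pi\alpha}\,\frac{\kappa(k)\varepsilon(k)}{\sqrt{2(2\pi)^3|k|}},\qquad
A(x)=\int g(k)\big(e^{-ik\cdot x}a^*(k)+e^{ik\cdot x}a(k)\big)dk .
\]

\begin{hypothesis}\label{hyp:kappa}
The cutoff $\kappa$ is real, measurable and rotation invariant, and it satisfies $|\kappa(k)-1|\le C|k|$ and $|\kappa(k)|\le C(1+|k|)^{-3}$ for some $C$.
\end{hypothesis}

A sharp cutoff and $\kappa(k)=e^{-|k|}$ are examples. With $p=-i\nabla_x$ and a potential $U$ we define, in $L^2(\R^3)\otimes\FF$ and in $\FF$ respectively,
\[
H^U=\tfrac12(p+A(x))^2+U(x)+\Hf,\qquad H(P)=\tfrac12(P-\Pf+A(0))^2+\Hf .
\]
The unitary $e^{ix\cdot\Pf}$ transforms $H^U$ into $H(p)+U(x)$. Thus $H(P)$ describes a free electron with total momentum $P\in\R^3$.

\begin{theorem}[\cite{Hi02,HH08,Hi07,LMS}]\label{thm:sa}
For every $\alpha$ the operator $H(P)$ is self-adjoint on $\mathcal D(\Pf^2)\cap\mathcal D(\Hf)$. If $U$ is infinitesimally bounded with respect to $-\Delta$, then $H^U$ is self-adjoint on $\mathcal D(-\Delta+\Hf)$ and bounded below.
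\end{theorem}

Let $E(P)=\inf\spec H(P)$ and $E=E(0)$. The next proposition defines the renormalized mass.

\begin{proposition}\label{prop:mass}
Assume Hypothesis \ref{hyp:kappa}. Then $E$ is a simple eigenvalue of $H(0)$, and there is an $m\in[1,\infty)$ such that $E(P)=E+\frac{P^2}{2m}+O(|P|^3)$ as $P\to0$.
\end{proposition}

The first assertion is due to \cite{HSi,Hi07}. We will reprove it along the way. We denote the normalized eigenvector by $\psi$.

\begin{hypothesis}\label{hyp:V}
$V(x)=-\int|x-y|^{-1}d\varrho(y)$, where $\varrho$ is a finite signed measure with compact support and $\varrho(\R^3)>0$.
\end{hypothesis}

This covers hydrogen, extended nuclei and one-electron molecules. For $\zeta>0$ let
\[
V_\zeta(x)=\zeta^2V(\zeta x),\qquad H_\zeta=H^{V_\zeta}.
\]
If $V(x)=-1/|x|$, then $V_\zeta(x)=-\zeta/|x|$. We compare $H_\zeta$ with the Schr\"odinger operator for the renormalized mass,
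\[
\Hat=\frac{p^2}{2m}+V .
\]
Its negative spectrum is discrete and its lowest eigenvalue $\Eat<0$ is simple. For an eigenvalue $\lambda<0$ we denote the eigenspace by $\NN_\lambda$. For $\varphi\in\NN_\lambda$ let $\varphi_\zeta(x)=\zeta^{3/2}\varphi(\zeta x)$. We define the dressed state by
\[
(J\varphi)(x)=\varphi_\zeta(x)\,e^{-ix\cdot\Pf}\psi .
\]
The map $J:\NN_\lambda\to L^2(\R^3)\otimes\FF$ is an isometry.

The level shift involves two real constants $c_{\rm K}$ and $c_{\rm D}$. They are defined in Proposition \ref{prop:coeff} in terms of the free electron, so they depend only on $\alpha$ and $\kappa$.

\begin{definition}
Let $D=\Hat-\lambda$. The {\bf level shift operator} $L_\zeta$ on $\NN_\lambda$ is defined by
\begin{align}
\inn{\varphi,L_\zeta\varphi'}={}&\Big(\frac{\alpha}{3\pi m^2}\log\frac1{\zeta^2}+c_{\rm D}\Big)\inn{\varphi,(\Delta V)\varphi'}+c_{\rm K}\inn{p^2\varphi,p^2\varphi'}\nonumber\\
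&-\frac{2\alpha}{3\pi m^2}\sum_{j=1}^3\inn{p_j\varphi,D\log(D-i0)\,p_j\varphi'} .\label{defL}
\end{align}
Here $\Delta V=4\pi\varrho$, and $\log(s-i0)=\log|s|-i\pi$ for $s<0$.
\end{definition}

All terms are finite by Lemma \ref{lem:at}. The imaginary part of $L_\zeta$ is $-\Gamma/2$, where
\begin{equation}\label{einstein}
\inn{\varphi,\Gamma\varphi}=\frac{4\alpha}{3m^2}\sum_{j=1}^3\inn{p_j\varphi,|D|1_{D<0}\,p_j\varphi}\ge0
\end{equation}
is Einstein's rate of spontaneous emission. For $\lambda=\Eat$ the operator $L_\zeta$ is a real number. We now state the first main result. In both theorems $\alpha>0$ is arbitrary and $\delta>0$ is a numerical constant.

\begin{theorem}\label{thm:main0}
Assume Hypotheses \ref{hyp:kappa} and \ref{hyp:V}, and let $\lambda=\Eat$. Then, as $\zeta\downarrow0$,
\[
\inf\spec H_\zeta=E+\zeta^2\Eat+\zeta^4L_\zeta+O(\zeta^{4+\delta}).
\]
\end{theorem}

The excited levels are embedded in the continuous spectrum. They are described by the second main result.

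\begin{theorem}\label{thm:main1}
Assume Hypotheses \ref{hyp:kappa} and \ref{hyp:V}, and let $\lambda$ be any negative eigenvalue of $\Hat$. There is a constant $C$ such that the following holds for all sufficiently small $\zeta$.
\begin{enumerate}[(i)]
\item If $|w|\le\zeta^{-1}$ and $\zeta\le\im w\le1$, then
\[
\big\|\zeta^4J^*(H_\zeta-E-\zeta^2\lambda-\zeta^4w)^{-1}J-(L_\zeta-w)^{-1}\big\|\le \frac{C\zeta^\delta}{(\im w)^2}.
\]
\item If $0\le t\le\zeta^{-4-\delta}$, then
\[
\big\|J^*e^{-it(H_\zeta-E-\zeta^2\lambda)}J-e^{-it\zeta^4L_\zeta}\big\|\le C\zeta^\delta .
\]
\end{enumerate}
\end{theorem}

For hydrogen we obtain Bethe's formula. For a normalized eigenfunction $\varphi$ with quantum numbers $n,l$, the Bethe logarithm is the pure number
\[
\log k_0(n,l)=\frac{n^3}{2m^3}\sum_j\inn{p_j\varphi,D\log(2|D|/m)\,p_j\varphi}.
\]

\begin{corollary}\label{cor:H}
Let $V(x)=-1/|x|$. On the states with quantum numbers $n,l$ the operator $L_\zeta$ equals $S_{nl}-\frac i2\Gamma_{nl}$, with $\Gamma_{nl}$ given by \eqref{einstein} and
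\begin{align*}
S_{nl}={}&\frac{4\alpha m}{3\pi n^3}\Big(\delta_{l0}\log\frac{2}{m\zeta^2}-\log k_0(n,l)\Big)\\
&+\frac{4m^3}{n^3}\delta_{l0}\,c_{\rm D}+\frac{m^4}{n^4}\Big(\frac{8n}{2l+1}-3\Big)c_{\rm K}.
\end{align*}
In particular $\inf\spec H_\zeta=E-\frac m2\zeta^2+\zeta^4S_{10}+O(\zeta^{4+\delta})$, and the $2S$ level lies above the $2P$ level by $\frac{\alpha m}{6\pi}\zeta^4\log\zeta^{-2}+O(\zeta^4)$.
\end{corollary}

\begin{proof}
$L_\zeta$ commutes with rotations and each $l$ occurs once in $\NN_\lambda$, so $L_\zeta$ is diagonal in $l$. Now use Lemma \ref{lem:at}(c) and the values \cite{BS}
\[
\inn{\varphi,(\Delta V)\varphi}=4m^3n^{-3}\delta_{l0},\qquad \|p^2\varphi\|^2=m^4n^{-4}\big(8n/(2l+1)-3\big).\qedhere
\]
\end{proof}

\begin{remark}
The constants $c_{\rm K}$ and $c_{\rm D}$ multiply a kinetic term $p^4$ and a Darwin term $\Delta V$. They are the same for all levels and all potentials. So once $m$ and two suitable level shifts are known, all other levels are determined up to $o(\zeta^4)$ without reference to the cutoff.
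\end{remark}

\section{Outline of the Proof}\label{sec:outline}

Section \ref{sec:pos} collects the consequences of symmetry and positivity. In Section \ref{sec:gap} we show that the free electron with infrared cutoff $\sigma$ has a gap of order $\sigma$. In Section \ref{sec:shell} we expand its ground state in the momentum and determine how the coefficients depend on $\sigma$. This proves Proposition \ref{prop:mass}. In Section \ref{sec:hard} we add the potential, keeping a cutoff $\sigma$ slightly larger than $\zeta^2$. In Section \ref{sec:soft} we restore the photons below $\sigma$. The theorems are proved in Section \ref{sec:main}.

Constants $C,c>0$ may depend on $\alpha,\kappa,V,\lambda$, but not on $\zeta$ or on infrared cutoffs. Operator inequalities are meant in the sense of forms. For a function $F$ of $\omega=|k|$ we have
\begin{equation}\label{angular}
\int g_i(k)g_j(k)F(|k|)\,dk=\delta_{ij}\frac{2\alpha}{3\pi}\int_0^\infty\kappa(\omega)^2F(\omega)\,\omega\,d\omega .
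\end{equation}

For $\sigma\ge0$ let $\FF_\sigma\subset\FF$ be the Fock space of the photons with $|k|>\sigma$. We write $A_\sigma$, $H_\sigma^U$, $H_\sigma(P)$ for the operators built from these photons only. Let $E_\sigma(P)=\inf\spec H_\sigma(P)$, $E_\sigma=E_\sigma(0)$, and
\[
h_\sigma(P)=H_\sigma(P)-E_\sigma,\quad e_\sigma(P)=E_\sigma(P)-E_\sigma,\quad \Pi=\Pf-A_\sigma(0),\quad v(P)=P-\Pi .
\]

For $0\le\tau<\sigma\le1$ we have $\FF_\tau=\FF_\sigma\otimes\FF^<$. The superscript $<$ refers to the photons with $\tau<|k|\le\sigma$. We decompose
\begin{equation}\label{split}
H_\tau^U-\inf\spec H_\sigma^U=K+W_1+W_2,\qquad K=H^U_\sigma-\inf\spec H^U_\sigma+\Hf^<,
\end{equation}
where $W_1=(p+A_\sigma(x))\cdot A^<(x)$ and $W_2=\frac12A^<(x)^2$. In the same way
\[
H_\tau(P)-E_\sigma=K(P)+W_1(P)+W_2,\qquad K(P)=h_\sigma(P-\Pf^<)+\Hf^<,
\]
where $W_1(P)=v(P-\Pf^<)\cdot A^<(0)$ and $W_2=\frac12A^<(0)^2$. From now on $U$ is $0$ or $V_\zeta$.

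\section{Symmetries and Positivity}\label{sec:pos}

The rotation group acts unitarily on $\FF$. It leaves $\FF_\sigma$ and $\Hf$ invariant, and $\Pf$ and $A_\sigma(0)$ transform as vectors, cf.\ \cite[Section 4]{HL}. Hence $H_\sigma(P)$ depends, up to unitary equivalence, only on $|P|$.

Let $\mathcal C$ be complex conjugation of the photon wave functions in momentum space. We call its fixed vectors real. Since $g$ is real, $\mathcal C$ commutes with $H_\sigma(P)$ for real $P$. For complex $P$ the operator $H_\sigma(P)$ is symmetric with respect to the bilinear form $(\phi,\phi')=\inn{\mathcal C\phi,\phi'}$.

Let $B$ be Brownian motion in $\R^3$ starting at $0$, and let
\begin{equation}\label{action}
S_t=\frac1{2\pi}\int dk\int_\R dk_0\,\frac{|k|}{k_0^2+k^2}\Big|g(k)\cdot\int_0^te^{-ik_0s-ik\cdot B_s}dB_s\Big|^2 .
\end{equation}
We use the following results of Hiroshima. They also hold if $g$ is multiplied by a bounded real function of $|k|$, and on the spaces $\FF_\sigma$.

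\begin{theorem}[\cite{Hi97,Hi00,Hi07}]\label{thm:FK}
There is a unitary identification of $\FF$ with the $L^2$-space of a probability space, sending $\Omega$ to $1$, such that for $t>0$ the following holds.
\begin{enumerate}[(a)]
\item $e^{-tH^U}$ preserves positivity, and for real $f\in L^2(\R^3)$
\[
\inn{f\otimes\Omega,e^{-tH^U}f\otimes\Omega}=\int dx\,\EE\big[f(x)f(x+B_t)\,e^{-\int_0^tU(x+B_s)ds}\,e^{-S_t}\big].
\]
\item $e^{-tH(P)}=\EE[e^{iP\cdot B_t}T_t]$ weakly. Here $T_t$ is a random contraction which does not depend on $P$, is almost surely positivity improving, and satisfies $\inn{\Omega,T_t\Omega}=e^{-S_t}$.
\end{enumerate}
\end{theorem}

The identification is the Schr\"odinger representation composed with $e^{i\pi N/2}$.

\begin{lemma}\label{lem:pos}
\begin{enumerate}[(a)]
\item $E_\sigma(P)\ge E_\sigma=-\lim_{t\to\infty}t^{-1}\log\EE e^{-S_t}$, with $S_t$ formed from the photons with $|k|>\sigma$.
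\item $\inf\spec H^U$ and $E$ are nondecreasing functions of $|\kappa|$.
\item If $H(P)\phi=E\phi$ and $\phi\ne0$, then $P=0$. The kernel of $H(0)-E$ has dimension at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e^{-tH}$ preserves positivity and $\Psi$ is strictly positive, then $\inf\spec H=-\lim t^{-1}\log\inn{\Psi,e^{-tH}\Psi}$. This is because the vectors bounded by multiples of $\Psi$ are dense. Now (a) follows from $|e^{-tH_\sigma(P)}\phi|\le e^{-tH_\sigma(0)}|\phi|$, and (b) holds because $S_t$ is nondecreasing in $|\kappa|$.

For (c) let $\|\phi\|=1$. In the chain
\[
e^{-E}=\EE\big[e^{iP\cdot B_1}\inn{\phi,T_1\phi}\big]\le\EE\inn{|\phi|,T_1|\phi|}\le e^{-E}
\]
equality holds throughout. Suppose that the phase of $\phi$ is not constant. Then there are $c>0$ and sets $X_1,X_2$ of positive measure such that for each $\vartheta\in\R$ we have $|\phi|-\re e^{i\vartheta}\phi\ge c1_{X_i}$ for $i=1$ or $i=2$. Hence
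\[
|T_1\phi|\le T_1|\phi|-c\min_iT_11_{X_i}<T_1|\phi|
\]
almost everywhere, which contradicts equality. So the phase is constant. Equality now forces $e^{iP\cdot B_1}=1$ almost surely, that is, $P=0$. Finally $|\phi|=e^E\,\EE T_1|\phi|$ is strictly positive, so no two such vectors are orthogonal.
\end{proof}

The next lemma replaces the smallness of the coupling constant.

\begin{lemma}\label{lem:rel}
Let $0\le\tau<\sigma\le1$.
\begin{enumerate}[(a)]
\item $0\le\inf\spec H^U_\tau-\inf\spec H^U_\sigma\le C\sigma^2$ and $0\le E_\tau-E_\sigma\le C\sigma^2$.
\item $\|A_j^<(x)\phi\|\le C\sigma^{1/2}\|(\Hf^<+\sigma)^{1/2}\phi\|$, and
\[
\pm W_1\le C\sigma^{1/2}(K+\sigma),\qquad 0\le W_2\le C\sigma(K+\sigma).
\]
The same holds with $W_1(P)$ and $K(P)$.
\item Let $(X,v)$ be $(h_\sigma(P),v(P))$, $(K(P),v(P-\Pf^<))$ or $(K,p+A_\sigma(x))$. Then for all $\eta>0$
\[
\|(X+\eta)^{-1/2}v_j(X+\eta)^{-1/2}\|\le\eta^{-1/2}.
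\]
Moreover $h_\sigma(P+q)\le2h_\sigma(P)+q^2$ for all $q\in\R^3$.
\item The number $k(P)=\inf\spec K(P)$ satisfies
\[
\inf_q\big(e_\sigma(P-q)+|q|\big)\le k(P)\le e_\sigma(P),\qquad |e_\tau(P)-k(P)|\le C\sigma^{1/2}(k(P)+\sigma).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The lower bounds in (a) are Lemma \ref{lem:pos}(b). The upper bounds follow with trial vectors $\phi\otimes\Omega$, since $\int^<|g|^2\le C\sigma^2$.

The first estimate in (b) is the standard bound on field operators together with $\int^<|g|^2/|k|\le C\sigma$. It implies the bound on $W_2$. Now multiply $g$ by $\mu\in\R$ on $\tau<|k|\le\sigma$. Lemma \ref{lem:pos}(a),(b) gives $K+\mu W_1+\mu^2W_2\ge0$, and likewise for each $P$. Take $\mu=\pm\sigma^{-1/2}$.

In (c), the operator $X+q\cdot v+q^2/2$ is $h_\sigma(P+q)$, $K(P+q)$ or $e^{-iq\cdot x}Ke^{iq\cdot x}$, so it is nonnegative. Thus $\pm q\cdot v\le X+q^2/2$, and both claims follow.

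The first part of (d) holds because $\Hf^<\ge|\Pf^<|$. The second part follows from (a) and (b).
\end{proof}

\section{The Spectral Gap}\label{sec:gap}

\begin{lemma}\label{lem:compact}
Let $P\in\R^3$ and $\sigma_n\downarrow0$. Let $\phi_n\in\ran1_{[0,\sigma_n/2]}(h_{\sigma_n}(P))$ be unit vectors. Then a subsequence converges in $\FF$ to a vector $\phi$ with $H(P)\phi=E\phi$.
\end{lemma}

\begin{proof}
We drop the index $n$ and write $h=h_\sigma(P)$ and $R_k=(h_\sigma(P-k)+|k|)^{-1}$ for $|k|>\sigma$. Then $\|R_k\|\le1/|k|$. By Theorem \ref{thm:sa}, $a(k)\phi$ lies in the form domain of $h$ for almost every $k$. The commutation relations and $k\cdot g(k)=0$ give the pull-through formula
\[
a(k)\phi=R_k\big(a(k)h\phi-g(k)\cdot v(P)\phi\big).
\]
We iterate it. After $i$ steps the remainder has $L^2(dk)$-norm at most $\sigma^{-i}\|N^{1/2}h^i\phi\|\le C_\sigma2^{-i}$. Hence
\[
a(k)\phi=-g(k)\cdot y(k),\qquad y(k)=\sum_{i\ge0}R_k^{i+1}v(P)h^i\phi .
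\]

Let $\phi'$ be a unit vector in $\ran1_{[0,\sigma/2]}(h)$ and $|k|\le1$. Lemma \ref{lem:rel}(c) gives
\[
\|R_k^{1/2}v_j(P)R_k^{1/2}\|\le2|k|^{-1/2},\qquad\|R_k^{-1/2}\phi'\|\le C|k|^{1/2}.
\]
So $\|R_kv_j(P)\phi'\|\le C|k|^{-1/2}$. For $|k|\ge1$ this follows from $\|v_j(P)\phi'\|\le C$. Since $\|R_k\|\,\sigma/2\le1/2$, we obtain
\begin{equation}\label{number}
\|a(k)\phi\|\le C|g(k)||k|^{-1/2}.
\end{equation}
The right hand side is square integrable. In particular $\inn{\phi_n,N\phi_n}\le C$.

Fix $\eta>0$. By \eqref{number} there is a shell $r\le|k|\le1/r$ whose complement contributes at most $\eta$ to $\int\|a(k)\phi_n\|^2dk$. On this shell $R_k$ is Lipschitz in $k$, by the resolvent identity. So $y$ is Lipschitz there, uniformly in $n$ once $\sigma_n<r$. Divide the shell into finitely many small cells $X_i$, and let $\pi$ be the projection onto the span of the functions $g_j1_{X_i}$. If the cells are small enough, then
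\[
\inn{\phi_n,(1-\Gamma(\pi))\phi_n}\le\inn{\phi_n,d\Gamma(1-\pi)\phi_n}\le2\eta
\]
for large $n$, where $\Gamma$ and $d\Gamma$ denote second quantization. The projections $\Gamma(\pi)1_{N\le n_0}$ have finite rank. Hence $(\phi_n)$ is relatively compact.

Finally $\inn{\phi_n,H(P)\phi_n}\le E_{\sigma_n}+\sigma_n/2+C\sigma_n^2\to E$. Since $H(P)\ge E$ and its form is lower semicontinuous, every limit point satisfies $H(P)\phi=E\phi$.
\end{proof}

\begin{proposition}\label{prop:gap}
\begin{enumerate}[(a)]
\item $E$ is a simple eigenvalue of $H(0)$, with a real unit eigenvector $\psi$. There is a $\sigma_0>0$ such that for $0<\sigma\le\sigma_0$ zero is a simple eigenvalue of $h_\sigma(0)$ and there is no spectrum in $(0,\sigma/2)$. The real unit eigenvectors $\psi_\sigma$ can be chosen such that $\psi_\sigma\to\psi$ as $\sigma\to0$.
\item $E(P)>E$ for all $P\ne0$.
\end{enumerate}
\end{proposition}

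\begin{proof}
(a) The range of $1_{[0,\sigma/2]}(h_\sigma(0))$ is nonzero, so Lemma \ref{lem:compact} provides an eigenvector of $H(0)$. It is unique by Lemma \ref{lem:pos}(c). If the range had dimension at least two along a sequence $\sigma_n\to0$, then Lemma \ref{lem:compact} would give two orthonormal eigenvectors. The convergence of $\psi_\sigma$ follows from the same lemma.

(b) Suppose $e_0(P)=0$. Lemma \ref{lem:rel}(d) with $\tau=0$ gives $k(P)\le C\sigma^{3/2}$ for small $\sigma$. By Lemma \ref{lem:rel}(c) we have $e_\sigma(P)\le2e_\sigma(P-q)+q^2$, so that $k(P)\ge\min\{1,e_\sigma(P)/2\}$. Hence $e_\sigma(P)<\sigma/2$ for small $\sigma$. Lemma \ref{lem:compact} applies, and Lemma \ref{lem:pos}(c) gives $P=0$.
\end{proof}

\section{The Mass Shell}\label{sec:shell}

Let $0<\sigma\le\sigma_0$, $\ell=\log(1/\sigma)$, $h=h_\sigma(0)$, and
\[
\UU_\sigma=\{P\in\C^3:|P|\le c\,\sigma^{1/2}\}.
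\]
We will decrease $c$ and $\sigma_0$ finitely many times without saying so.

By Proposition \ref{prop:gap} and Lemma \ref{lem:rel}(c), Lemma \ref{lem:pert} applies to $h_\sigma(P)=h-P\cdot\Pi+P^2/2$ for $P\in\UU_\sigma$. So $e_\sigma(P)$ extends to an analytic simple eigenvalue on $\UU_\sigma$, and it is the only spectral point with real part at most $\sigma/4$. It has an analytic eigenvector $\psi_\sigma(P)$ with $\inn{\psi_\sigma,\psi_\sigma(P)}=1$, and
\begin{equation}\label{apriori}
|e_\sigma(P)|\le\frac\sigma{16},\quad \|\psi_\sigma(P)-\psi_\sigma\|\le\frac12,\quad\|(h+\sigma)^{1/2}\psi_\sigma(P)\|\le C\sigma^{1/2}.
\end{equation}
By rotation invariance the Taylor series have the form
\[
e_\sigma(P)=\frac{P^2}{2m_\sigma}+c_\sigma(P^2)^2+\cdots,\qquad \psi_\sigma(P)=\psi_\sigma+\psi^{(1)}(P)+\psi^{(2)}(P)+\cdots .
\]
The homogeneous terms $\psi^{(n)}$ have real coefficients orthogonal to $\psi_\sigma$. We write $\psi^{(1)}(P)=P\cdot\chi$. Rotation invariance of $\|\psi_\sigma(P)\|$ for real $P$ shows that $\inn{\chi_i,\chi_j}=\gamma_\sigma\delta_{ij}$ with a number $\gamma_\sigma$.

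With $\nu=\frac12-\frac1{2m_\sigma}$ the eigenvalue equation gives
\begin{equation}\label{RS}
h\psi^{(1)}=P\cdot\Pi\psi_\sigma,\qquad h\psi^{(2)}=P\cdot\Pi\psi^{(1)}-\nu P^2\psi_\sigma .
\end{equation}
Therefore $\inn{\psi_\sigma,\Pi\psi_\sigma}=0$ and $\inn{\chi_i,\Pi_j\psi_\sigma}=\inn{\chi_i,h\chi_j}=\nu\delta_{ij}$. In particular $1/m_\sigma\le1$.

We first show that the mass is bounded. The relation between the mass and the variance of the path goes back to \cite{Sp87}.

\begin{lemma}\label{lem:finite}
There is a constant $M$, independent of $\sigma$, such that $1/m_\sigma\ge1/M$.
\end{lemma}

\begin{proof}
For $\beta\in\R^3$ let $Z_t(\beta)=\EE[e^{\beta\cdot B_t-S_t}]=\inn{\Omega,e^{-tH_\sigma(-i\beta)}\Omega}$. Let $\EE'$ be the expectation with the weight $e^{-S_t}/Z_t(0)$. For $w\in\R^3$ let $S^w$ be $S_t$ evaluated on the path $B_s+sw$.

The Cameron--Martin formula and Jensen's inequality give
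\[
\log\frac{Z_t(\beta)}{Z_t(0)}\ge t\Big(\beta\cdot w-\frac{w^2}2\Big)+(\beta-w)\cdot\EE'B_t-\EE'[S^w-S^0].
\]
The reflection $B\to-B$ preserves $\EE'$ and exchanges $S^w$ and $S^{-w}$. So $\EE'B_t=0$, and the last expectation equals $\frac12\EE'[S^w+S^{-w}-2S^0]$. A shift of $k_0$ in \eqref{action} yields
\[
S^w=\frac1{2\pi}\int dk\int dk_0\frac{|k|}{(k_0-k\cdot w)^2+k^2}\Big|g(k)\cdot\int_0^te^{-ik_0s-ik\cdot B_s}(dB_s+w\,ds)\Big|^2 .
\]
For $|w|\le1/2$ the fraction and its first two derivatives in $w$ are bounded by $C|k|/(k_0^2+k^2)$. Moreover
\[
\int dk\int dk_0\frac{|k|\,|g(k)|^2}{k_0^2+k^2}\Big|\int_0^te^{-ik_0s-ik\cdot B_s}ds\Big|^2\le2\pi t\int\frac{|g(k)|^2}{|k|}dk .
\]
Hence $|S^w+S^{-w}-2S^0|\le Cw^2(S_t+t)$. Since the weight is a decreasing function of $S_t$, we have $\EE'S_t\le\EE S_t\le\frac t2\int|g|^2$.

Thus $\log(Z_t(\beta)/Z_t(0))\ge t(\beta\cdot w-Mw^2/2)$, with $M$ independent of $\sigma$ and $t$. Take $\beta$ small and $w=\beta/M$, and let $t\to\infty$. The growth rate of the holomorphic semigroup $e^{-tH_\sigma(-i\beta)}$ is given by its spectrum. Together with Lemma \ref{lem:pos}(a) this gives $-e_\sigma(-i\beta)\ge\beta^2/(2M)$. Now let $\beta\to0$.
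\end{proof}

The next lemma describes one step of the iteration.

\begin{lemma}\label{lem:step}
The limit $m=\lim_{\sigma\to0}m_\sigma\in[1,\infty)$ exists, and $|1/m_\sigma-1/m|\le C\sigma$. The third derivatives of $e_\sigma$ are bounded on $\UU_\sigma$, uniformly in $\sigma$. For $\sigma/2\le\tau<\sigma$ and $P\in\UU_\sigma$ we have
\begin{align}
E_\tau(P)&=E_\sigma(P)+\frac{\alpha(\sigma^2-\tau^2)}{2\pi m}-\frac{2\alpha(\sigma-\tau)}{3\pi m^2}P^2+O(\sigma^{5/2}),\label{stepE}\\
\psi_\tau(P)&=\psi_\sigma(P)\otimes\Omega-\frac1m\,\psi_\sigma\otimes\int^<\frac{P\cdot g(k)}{|k|}a^*(k)\Omega\,dk+O(\ell\sigma).\label{steppsi}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: analyticity in the soft coupling.} The operator $K(0)$ has the simple eigenvalue zero, with eigenvector $\psi_\sigma\otimes\Omega$, and no spectrum in $(0,\sigma/2)$. For $\mu\in\C$ the operator $K(P)+\mu W_1(P)+\mu^2W_2$ differs from $K(0)$ by
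\[
P\cdot v(-\Pf^<)+\tfrac12P^2+\mu W_1(0)+\mu P\cdot A^<(0)+\mu^2W_2 .
\]
By Lemma \ref{lem:rel}(b),(c), Lemma \ref{lem:pert} applies for $P\in\UU_\sigma$ and $|\mu|\le c\sigma^{-1/2}$. It gives an analytic eigenvalue of size $O(\sigma)$ and an analytic eigenvector $\phi(P,\mu)$ of norm $O(1)$. Conjugation with $(-1)^{N^<}$ shows that the eigenvalue is even in $\mu$. Cauchy's estimates, used at $\mu=1$, give
\begin{align*}
E_\tau(P)&=E_\sigma(P)+E^{(2)}(P)+O(\sigma^3),&E^{(2)}(P)&=O(\sigma^2),\\
\phi(P,1)&=\psi_\sigma(P)\otimes\Omega+\phi^{(1)}(P)+O(\sigma),&\phi^{(1)}(P)&=O(\sigma^{1/2}).
\end{align*}
Here $E^{(2)}$ and $\phi^{(1)}$ are Taylor coefficients in $\mu$. The vector $\phi^{(1)}$ contains exactly one photon of $\FF^<$. Hence $\inn{\phi(0,1),\phi(P,1)}=1+O(\sigma)$, and therefore $\psi_\tau(P)=(1+O(\sigma))\phi(P,1)$.

\emph{Step 2: a priori bounds.} By Step 1 and Cauchy's estimates in $P$, a derivative of order $n\le3$ of $E_\tau-E_\sigma$ is $O(\sigma^{2-n/2})$. The first derivatives of $\psi_\tau-\psi_\sigma\otimes\Omega$ are $O(1)$. We sum these bounds over dyadic scales and use Lemma \ref{lem:finite}. This gives the first two sentences of the lemma, and on $\UU_\sigma$
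\begin{equation}\label{crude}
\nabla e_\sigma=\frac Pm+O(\sigma),\qquad\partial_i\partial_je_\sigma=\frac{\delta_{ij}}m+O(\sigma^{1/2}),\qquad\|\nabla\psi_\sigma(P)\|\le C\ell .
\end{equation}

\emph{Step 3: the coefficients.} Write $\psi_P=\psi_\sigma(P)$, $e=e_\sigma(P)$, $v_g=g(k)\cdot v(P)$ and $\partial=g(k)\cdot\nabla_P$. For $\tau<|k|\le\sigma$ let
\[
R_k=(h_\sigma(P-k)-e+|k|)^{-1},\qquad\tilde R_k=(h_\sigma(P)-e+|k|)^{-1}.
\]
The formulas of Rayleigh and Schr\"odinger, which extend to complex $P$ by analyticity, read
\[
\phi^{(1)}(P;k)=-R_kv_g\psi_P,\qquad E^{(2)}(P)=\int^<\Big[\frac{|g|^2}2-\frac{(v_g\psi_P,R_kv_g\psi_P)}{(\psi_P,\psi_P)}\Big]dk .
\]
By Lemma \ref{lem:rel}(c) and \eqref{apriori}, both $R_k^{-1}$ and $\tilde R_k^{-1}$ are small form perturbations of $h+|k|$. Their difference has relative size $O(\sigma^{1/2})$. Thus
\[
\|(h+\sigma)^{1/2}(R_k-\tilde R_k)(h+\sigma)^{1/2}\|\le C\sigma^{1/2},\qquad\|(h+\sigma)^{-1/2}v_g\psi_P\|\le C|g| .
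\]
So replacing $R_k$ by $\tilde R_k$ changes $\phi^{(1)}$ by $O(\sigma)$ and $E^{(2)}$ by $O(\sigma^{5/2})$.

Differentiating the eigenvalue equation gives $v_g\psi_P=(\partial e)\psi_P-(h_\sigma(P)-e)\partial\psi_P$. Hence
\begin{equation}\label{Rv}
\tilde R_kv_g\psi_P=\frac{\partial e}{|k|}\psi_P-\partial\psi_P+|k|\tilde R_k\partial\psi_P=\frac{\partial e}{|k|}\psi_P+O(\ell|g|).
\end{equation}
By \eqref{crude} this equals $\frac{P\cdot g}{m|k|}\psi_\sigma+O(\ell|g|)$, which proves \eqref{steppsi}.

Next we pair the first form of \eqref{Rv} with $v_g\psi_P$. In the last term we move $\tilde R_k$ to the other side and use the second form. With $(v_g\psi_P,\psi_P)=(\partial e)(\psi_P,\psi_P)$ we find
\begin{align*}
(v_g\psi_P,\tilde R_kv_g\psi_P)={}&\frac{(\partial e)^2}{|k|}(\psi_P,\psi_P)\\
&-(v_g\psi_P,\partial\psi_P)+(\partial e)(\psi_P,\partial\psi_P)+O(\sigma\ell^2|g|^2).
\end{align*}
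Applying $\partial$ to $(v_g\psi_P,\psi_P)=(\partial e)(\psi_P,\psi_P)$ shows that the second and third terms add up to $\frac12(|g|^2-\partial^2e)(\psi_P,\psi_P)$. Therefore, by \eqref{crude},
\begin{align*}
E^{(2)}(P)&=\int^<\Big[\frac{\partial^2e}2-\frac{(\partial e)^2}{|k|}\Big]dk+O(\sigma^{5/2})\\
&=\int^<\Big[\frac{|g|^2}{2m}-\frac{(g\cdot P)^2}{m^2|k|}\Big]dk+O(\sigma^{5/2}).
\end{align*}
Now \eqref{stepE} follows from \eqref{angular} and Hypothesis \ref{hyp:kappa}.
\end{proof}

\begin{proposition}\label{prop:coeff}
There are real constants $c_{\rm K}$ and $c_{\rm D}$ such that, as $\sigma\to0$,
\begin{align*}
E-E_\sigma&=\frac{\alpha\sigma^2}{2\pi m}+O(\sigma^{5/2}),&\frac1{2m_\sigma}&=\frac1{2m}+\frac{2\alpha\sigma}{3\pi m^2}+O(\sigma^{3/2}),\\
c_\sigma&=c_{\rm K}+O(\sigma^{1/2}),&\frac{\gamma_\sigma}2&=\frac{\alpha}{3\pi m^2}\log\frac1\sigma+c_{\rm D}+O(\ell^2\sigma^{1/2}).
\end{align*}
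Moreover $\|\psi-\psi_\sigma\|\le C\sigma^{1/2}$, and $\|(h+1)\psi^{(n)}(P)\|\le C\ell^2|P|^n$ for $n=1,2$.
\end{proposition}

\begin{proof}
We apply Cauchy's estimates on $\UU_\sigma$ to the remainders in Lemma \ref{lem:step} and sum over dyadic scales. The Taylor coefficients of order $0$, $2$ and $4$ in \eqref{stepE} give the first three formulas.

The coefficient of order zero in \eqref{steppsi} gives the bound on $\psi-\psi_\sigma$. The coefficient of order one shows that $\chi_j$ changes in one step by an explicit vector orthogonal to $\FF_\sigma$, up to an error $O(\ell\sigma^{1/2})$. By \eqref{angular} and $\|\chi_j\|\le C\ell$,
\[
\gamma_\tau=\gamma_\sigma+\frac{2\alpha}{3\pi m^2}\log\frac\sigma\tau+O(\ell^2\sigma^{1/2}).
\]
This gives the fourth formula.

The coefficients of order two change by $O(\ell)$ in one step, so $\|\psi^{(2)}(P)\|\le C\ell^2|P|^2$. The bounds on $h\psi^{(n)}$ follow from \eqref{RS} and $\|\Pi_j\phi\|\le C\|(h+1)^{1/2}\phi\|$.
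\end{proof}

We also need the dispersion relation outside $\UU_\sigma$. Let $\mathsf t(P)=\min\{P^2,|P|\}$.

\begin{proposition}\label{prop:disp}
There is a $P_0>0$ such that for $0\le\sigma\le\sigma_0$ and $P\in\R^3$
\[
\Big|e_\sigma(P)-\frac{P^2}{2m}\Big|\le C(|P|+\sigma)P^2\quad\text{if }|P|\le P_0,\qquad\text{and}\qquad e_\sigma(P)\ge c\,\mathsf t(P).
\]
\end{proposition}

\begin{proof}
For $P\in\UU_\sigma$ the first bound is contained in Lemma \ref{lem:step}. Otherwise choose $\rho=CP^2>\sigma$ such that $2P\in\UU_\rho$, and use Lemma \ref{lem:rel}(d) for the pair $\sigma<\rho$. If $|q|\ge P^2$, then $e_\rho(P-q)+|q|\ge P^2$. If $|q|\le P^2$, then $e_\rho(P-q)=P^2/(2m)+O(|P|^3)$. Hence $k(P)$, and with it $e_\sigma(P)$, equals $P^2/(2m)+O(|P|^3)$.

This also gives the second bound for small $|P|$. For large $|P|$ we have $e_0(P)\ge c|P|-C$, because
\[
|P|\le|P-\Pf|+\Hf\le C(H(P)+1).
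\]
The function $e_0$ is continuous, and it is positive for $P\neq0$ by Proposition \ref{prop:gap}(b). So $e_0(P)\ge c|P|$ outside any ball around zero. Finally $e_\sigma\ge\frac12e_0-C\sigma^{3/2}$ by Lemma \ref{lem:rel}(d).
\end{proof}

Proposition \ref{prop:mass} follows from Proposition \ref{prop:gap}(a) and the case $\sigma=0$ of Proposition \ref{prop:disp}.

\section{The Hard Photons}\label{sec:hard}

From now on $\zeta$ is small and
\[
\sigma=\zeta^{2-\epsilon},
\]
where $\epsilon\in(0,1/10)$ is a numerical constant which will be fixed in Section \ref{sec:soft}. We write $O_\ell(b)$ for a quantity bounded by $C\ell^Cb$. We write $O_\epsilon(b)$ for a quantity bounded by $C\zeta^{-n\epsilon}b$, with a numerical $n$ independent of $\epsilon$.

The unitary $e^{ix\cdot\Pf}$ on $L^2(\R^3;\FF_\sigma)$ transforms $H_\sigma^{V_\zeta}-E_\sigma$ into
\[
\sH=h_\sigma(p)+V_\zeta(x),
\]
and it transforms $p+A_\sigma(x)$ into $v=v(p)$. In the momentum representation $V_\zeta$ is convolution with a function $\hat V_\zeta$ satisfying $|\hat V_\zeta(q)|\le C\zeta|q|^{-2}$. Let $D_\zeta=\frac{p^2}{2m}+V_\zeta-\zeta^2\lambda$.

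For a unit vector $\varphi\in\NN_\lambda$ let $u$ be the Fourier transform of $\varphi_\zeta$. Then $D_\zeta u=0$, and by Lemma \ref{lem:at}
\begin{equation}\label{udecay}
|u(p)|\le C\zeta^{5/2}(\zeta+|p|)^{-4}.
\end{equation}

We dress $u$ with the Taylor polynomial of $\psi_\sigma(p)$. Fix a real $\theta\in C_c^\infty(\R^3)$ which equals one for $|p|\le1$, and set
\[
\xi(p)=\psi_\sigma+\theta(p)\big(\psi^{(1)}(p)+\psi^{(2)}(p)\big),\qquad T\varphi=u\,\xi .
\]
Let $r(p)=(h_\sigma(p)-\frac{p^2}{2m})\xi(p)$ and $\delta_m=\frac1{2m_\sigma}-\frac1{2m}=O(\sigma)$. By \eqref{RS}, for $|p|\le1$,
\begin{equation}\label{r}
r=\delta_mp^2\xi+r_3+r_4,\qquad r_3=-p\cdot\Pi\psi^{(2)}+\nu p^2\psi^{(1)},\qquad r_4=\nu p^2\psi^{(2)} .
\end{equation}
The eigenvalue equation in orders three and four gives
\[
r_3=-h\psi^{(3)},\qquad c_\sigma|p|^4=-\inn{p\cdot\Pi\psi_\sigma,\psi^{(3)}}=\inn{\psi^{(1)},r_3}.
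\]
In particular $r_3$ and $r_4$ are orthogonal to $\psi_\sigma$. By Proposition \ref{prop:coeff}, $r_n=O_\ell(|p|^n)$. For $|p|\ge1$ we have $r=O_\ell(p^2)$ and $\nabla r=O_\ell(|p|)$.

Let $\beta$ be $\xi$ or $\partial_j\xi$, and let $f$ be a scalar function with $\|f\|_\zeta:=\|(1+p^2/\zeta^2)f\|<\infty$. Then
\begin{equation}\label{intertwine}
(\sH-\zeta^2\lambda)(f\beta)=(D_\zeta f)\beta+f\,\Big(h_\sigma(p)-\frac{p^2}{2m}\Big)\beta+w[\beta,f],
\end{equation}
where
\[
w[\beta,f](p)=\int\hat V_\zeta(p-p')f(p')\big(\beta(p')-\beta(p)\big)dp' .
\]
The errors will be measured with the weight
\[
G=\sigma\bar Q+\mathsf t(p)+\zeta^2,\qquad\bar Q=1-|\psi_\sigma\rangle\langle\psi_\sigma| .
\]

\begin{lemma}\label{lem:quasi}
\begin{enumerate}[(a)]
\item $\|G^{-1/2}fr\|=O_\ell(\zeta^2)\|f\|_\zeta$ and $\|G^{-1/2}w[\beta,f]\|=O_\ell(\zeta^{2+\epsilon/4})\|f\|_\zeta$.
\item For unit vectors $\varphi\in\NN_\lambda$ we have $\|T\varphi\|^2=1+O_\ell(\zeta^2)$,
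\[
\|G^{1/2}T\varphi\|=O_\ell(\zeta),\qquad\|G^{-1/2}(\sH-\zeta^2\lambda)T\varphi\|=O_\ell(\zeta^{2+\epsilon/4}),
\]
and
\begin{align*}
\inn{T\varphi,(\sH-\zeta^2\lambda)T\varphi}={}&\delta_m\zeta^2\|p\varphi\|^2+c_\sigma\zeta^4\|p^2\varphi\|^2\\
&+\tfrac12\gamma_\sigma\zeta^4\inn{\varphi,(\Delta V)\varphi}+O_\ell(\zeta^5).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{r} and the bounds following it,
\begin{equation}\label{Gr}
\|G^{-1/2}r(p)\|=O_\ell\big(\sigma|p|+|p|^3(\sigma+p^2)^{-1/2}\big)\quad\text{for }|p|\le1,
\end{equation}
and $\|G^{-1/2}r(p)\|=O_\ell(|p|^{3/2})$ for $|p|\ge1$. This gives the first bound.

The vector $\beta(p')-\beta(p)$ is orthogonal to $\psi_\sigma$, and its norm is $O_\ell(\min\{1,|p-p'|\})$. By Minkowski's inequality and rearrangement,
\begin{align*}
\|G^{-1/2}w[\beta,f]\|&\le O_\ell(\zeta)\,\|f\|_{L^1}\Big(\int\frac{\min\{|p|^{-2},|p|^{-4}\}}{\sigma+\mathsf t(p)}dp\Big)^{1/2}\\
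&=O_\ell(\zeta\sigma^{-1/4})\|f\|_{L^1}.
\end{align*}
Now use $\|f\|_{L^1}\le C\zeta^{3/2}\|f\|_\zeta$.

(b) The first two estimates follow from $\xi-\psi_\sigma\perp\psi_\sigma$ and $\|\xi-\psi_\sigma\|=O_\ell(\min\{1,|p|\})$. By \eqref{intertwine} we have $(\sH-\zeta^2\lambda)T\varphi=ur+w[\xi,u]$. From \eqref{udecay} and \eqref{Gr},
\[
\|G^{-1/2}ur\|^2=O_\ell(\sigma^2\zeta^2+\zeta^5\sigma^{-1/2}).
\]
With (a) this gives the third estimate.

For all $p$ we have
\[
\inn{\xi,r}=\delta_mp^2+c_\sigma|p|^4+O_\ell\big(\sigma|p|^4+\min\{|p|^5,|p|^4\}\big).
\]
By \eqref{udecay} the error contributes $O_\ell(\zeta^5)$ to $\inn{T\varphi,ur}$. Since $\xi$ is real, symmetrization in $p$ and $p'$ gives
\begin{equation}\label{symm}
\re\inn{u\xi,w[\xi,u]}=-\frac12\iint\overline{u(p)}\,\hat V_\zeta(p-p')u(p')\,\|\xi(p)-\xi(p')\|^2\,dp\,dp' .
\end{equation}
Here
\[
\|\xi(p)-\xi(p')\|^2=|p-p'|^2\big(\gamma_\sigma+O_\ell(\min\{1,|p|+|p'|\})\big).
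\]
Since $-q^2\hat V_\zeta(q)$ is the kernel of $\Delta V_\zeta$, the main term is $\frac12\gamma_\sigma\zeta^4\inn{\varphi,(\Delta V)\varphi}$. The error is at most $O_\ell(\zeta)\,\|u\|_{L^1}\|\min\{1,|p|\}u\|_{L^1}=O_\ell(\zeta^5)$.
\end{proof}

Let $\lambda_n(X)$ denote the $n$-th min-max value of an operator $X$.

\begin{lemma}\label{lem:lower}
There is a $C_0$ such that $\sH+C_0\zeta^2\ge cG+\zeta^2$. For each $n$ we have $\liminf_{\zeta\to0}\zeta^{-2}\lambda_n(\sH)\ge\lambda_n(\Hat)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:rel}(c) gives $2h_\sigma(p)+p^2\ge h\ge\frac\sigma2\bar Q$, and Proposition \ref{prop:disp} gives $h_\sigma(p)\ge c\,\mathsf t(p)$. Together they imply $h_\sigma(p)\ge c(\sigma\bar Q+\mathsf t(p))$. Hence for small $\eta>0$
\[
\sH\ge X+c\eta\,(\sigma\bar Q+\mathsf t(p)),\qquad X=(1-\eta)e_\sigma(p)+V_\zeta .
\]
The operator $X$ acts on the electron variable only.

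By Proposition \ref{prop:disp} there is a $p_\eta>0$ such that for small $\zeta$ we have $e_\sigma(p)\ge(1-\eta)p^2/(2m)$ if $|p|\le p_\eta$, and $e_\sigma(p)\ge c_\eta(1+|p|)$ otherwise. Split $f=f_1+f_2$ according to these two regions. By Lemma \ref{lem:at}(a),
\begin{align*}
2|\inn{f_2,V_\zeta f_1}|&\le\eta\|pf_1\|^2+C\eta^{-1}\zeta^2\|f_2\|^2,\\
|\inn{f_2,V_\zeta f_2}|&\le C\zeta\inn{f_2,|p|f_2}.
\end{align*}
So for small $\zeta$ the terms with $f_2$ are absorbed by its kinetic energy, and
\[
\inn{f,Xf}\ge\Big\langle f_1,\Big((1-C\eta)\frac{p^2}{2m}+V_\zeta\Big)f_1\Big\rangle .
\]
By scaling, $\zeta^{-2}\lambda_n(X)\ge\lambda_n\big((1-C\eta)p^2/(2m)+V\big)$.

The first claim follows by fixing $\eta$. For the second claim note that $X+c\eta\sigma\ge0$ for small $\zeta$, since $\sigma/\zeta^2\to\infty$. So the range of $\bar Q$ does not contribute to the negative spectrum of the lower bound. Now let $\zeta\to0$ and then $\eta\to0$.
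\end{proof}

We introduce the norms
\[
\|y\|_\pm=\|M^{\pm1/2}y\|,\qquad M=\zeta^{-2}\sH+C_0\ge1 .
\]
Lemma \ref{lem:lower} and Lemma \ref{lem:rel}(c) give
\begin{equation}\label{norms}
\|y\|_-\le C\zeta\|G^{-1/2}y\|,\qquad\|v_jy\|_-\le C\zeta\|y\|_+ .
\end{equation}

\begin{proposition}\label{prop:hard}
The operator $\sH$ has $\dim\NN_\lambda$ eigenvalues of the form $\zeta^2(\lambda+o(1))$, counted with multiplicity. The rest of its spectrum has distance at least $c\zeta^2$ from $\zeta^2\lambda$. Let $\sP$ be the spectral projection of these eigenvalues. There is a unitary $I:\NN_\lambda\to\ran\sP$ such that for unit vectors $\varphi$ we have $\|(I-T)\varphi\|_+=O_\ell(\zeta)$ and
\begin{align}
\inn{I\varphi,(\sH-\zeta^2\lambda)I\varphi}={}&\frac{2\alpha\sigma\zeta^2}{3\pi m^2}\|p\varphi\|^2+\zeta^4c_{\rm K}\|p^2\varphi\|^2\label{hard}\\
&+\zeta^4\Big(\frac{\alpha}{3\pi m^2}\log\frac1\sigma+c_{\rm D}\Big)\inn{\varphi,(\Delta V)\varphi}+O_\ell(\zeta^{4+\epsilon/2}).\nonumber
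\end{align}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:quasi}(b) to all eigenvalues of $\Hat$ up to $\lambda$. It shows that $\limsup\zeta^{-2}\lambda_n(\sH)\le\lambda_n(\Hat)$ whenever $\lambda_n(\Hat)\le\lambda$. With Lemma \ref{lem:lower} this proves the first two sentences.

Let $y=(\sH-\zeta^2\lambda)T\varphi$. Then $\|y\|_-=O_\ell(\zeta^{3+\epsilon/4})$ by \eqref{norms}. Hence
\[
\|(1-\sP)T\varphi\|_+\le C\zeta^{-2}\|y\|_-=O_\ell(\zeta^{1+\epsilon/4}).
\]
It follows that $T^*\sP T=1+O_\ell(\zeta^2)$, and that
\[
\inn{\sP T\varphi,(\sH-\zeta^2\lambda)\sP T\varphi}=\inn{T\varphi,y}+O_\ell(\zeta^{4+\epsilon/2}).
\]
Set $I=\sP T(T^*\sP T)^{-1/2}$, and insert Lemma \ref{lem:quasi}(b) and Proposition \ref{prop:coeff}.
\end{proof}

The next proposition gives the response of these states to a soft photon. Let
\[
z_1=\zeta^2\lambda+i\zeta^{7/3}.
\]

\begin{proposition}\label{prop:response}
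Let $\varphi,\varphi'\in\NN_\lambda$ be unit vectors, with corresponding functions $u,u'$. Then, uniformly for $0\le\omega\le\sigma$,
\begin{align*}
\inn{v_jI\varphi,(\sH-z_1+\omega)^{-1}v_jI\varphi'}={}&\Big(\frac12-\frac1{2m}\Big)\inn{\varphi,\varphi'}\\
&+\frac1{m^2}\inn{p_ju,(D_\zeta+\omega-i\zeta^{7/3})^{-1}p_ju'}+O_\epsilon(\zeta^{1/3}).
\end{align*}
\end{proposition}

\begin{proof}
Let $s=\omega-i\zeta^{7/3}$ and $R=(\sH-z_1+\omega)^{-1}$. By the spectral theorem $\|Ry\|_+\le C\zeta^{-7/3}\|y\|_-$. So by \eqref{norms}, replacing $I$ by $T$ causes an error $O_\ell(\zeta^{2/3})$.

Let $f=m^{-1}(D_\zeta+s)^{-1}p_ju'$. Then $\|f\|_\zeta=O_\epsilon(\zeta^{-4/3})$. We try $\phi=f\xi-u'\partial_j\xi$ as an approximation to $Rv_jT\varphi'$. From \eqref{intertwine} and
\[
\partial_jr=\Big(v_j-\frac{p_j}m\Big)\xi+\Big(h_\sigma(p)-\frac{p^2}{2m}\Big)\partial_j\xi
\]
we obtain
\[
R^{-1}\phi-v_jT\varphi'=fr+w[\xi,f]-w[\partial_j\xi,u']-u'\partial_jr-s\,u'\partial_j\xi .
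\]
After multiplication by $G^{-1/2}$ the first three terms have norm $O_\epsilon(\zeta^{2/3})$, by Lemma \ref{lem:quasi}(a). The fourth has norm $O_\ell(\zeta)$, by \eqref{r}. The fifth has norm $O_\ell(\sigma^{1/2})$, since $\partial_j\xi\perp\psi_\sigma$. By \eqref{norms},
\[
\inn{v_jT\varphi,Rv_jT\varphi'}=\inn{v_jT\varphi,\phi}+O_\epsilon(\zeta\cdot\zeta^{-7/3}\cdot\zeta^{5/3}).
\]
Finally, \eqref{RS} and the identities following it give
\[
\inn{v_j\xi,\xi}=\frac{p_j}{m_\sigma}+O_\ell(p^2),\qquad\inn{v_j\xi,\partial_j\xi}=-\nu+O_\ell(|p|).
\]
Hence $\inn{v_jT\varphi,\phi}=m^{-1}\inn{p_ju,f}+\nu\inn{u,u'}+O_\epsilon(\zeta^{2/3})$, and the claim follows.
\end{proof}

\section{The Soft Photons}\label{sec:soft}

Let $0\le\tau\le\zeta^{5/2}$. We restore the photons with $\tau<|k|\le\sigma$, and we apply $e^{ix\cdot\Pf}$ to the hard photons only. This transforms $H_\tau^{V_\zeta}-E_\sigma$ into
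\[
\hat H=K_0+W,\qquad K_0=\sH+\Hf^<,\qquad W=v\cdot A^<(x)+\tfrac12A^<(x)^2 .
\]
We extend the norms $\|\cdot\|_\pm$ by setting $M=\zeta^{-2}K_0+C_0$. Lemma \ref{lem:rel} gives
\begin{equation}\label{softnorms}
\|v_jy\|_-\le C\zeta\|y\|_+,\qquad\|A_j^<(x)y\|\le C\sigma\|y\|_+,\qquad\|Wy\|_-\le C\sigma^{3/2}\|y\|_+ .
\end{equation}
It also gives $\|e^{ik\cdot x}y\|_+\le C\|y\|_+$ for $|k|\le\sigma$. Since $\sigma^{3/2}=o(\zeta^2)$, we obtain equivalent norms if we replace $K_0$ by $\hat H$ in $M$. For an operator $X$ let
\[
\{X\}=\|M^{1/2}XM^{1/2}\| .
\]

We need exponential decay on the scale $1/\zeta$. The argument is the usual one, cf.\ \cite{Gr}.

\begin{lemma}\label{lem:decay}
There is a $c>0$ with the following property. Let $|z|\le C\zeta^2$, $\re z\le\zeta^2\lambda/2$ and $(\hat H-z)\Xi=Y$. Then
\[
\|e^{c\zeta|x|}\Xi\|+\|\Xi\|_++\zeta\|x_j\Xi\|_+\le C\big(\|\Xi\|+\zeta^{-2}\|e^{c\zeta|x|}Y\|\big).
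\]
The same holds for $\sH$ in place of $\hat H$.
\end{lemma}

\begin{proof}
For bounded real Lipschitz functions $F(x)$ we have the localization formula
\begin{equation}\label{IMS}
\re\inn{F^2\Xi,\hat H\Xi}=\inn{F\Xi,\hat HF\Xi}-\tfrac12\||\nabla F|\Xi\|^2 .
\end{equation}
We know that $\hat H\ge-C\zeta^2$. We also have $\hat H\ge V_\zeta$, because $E_\tau\ge E_\sigma$. Moreover $|V_\zeta|\le C\zeta^2/L$ for $|x|\ge L/\zeta$ and large $L$. A partition of unity on the scale $L/\zeta$, with $L$ large and fixed, therefore gives
\[
\hat H\ge\zeta^2\lambda/8-C\zeta^21_{|x|\le2L/\zeta}.
\]
Use \eqref{IMS} with $F=\exp\min\{c\zeta|x|,n\}$ and $c^2\le|\lambda|/4$. We find
\[
\tfrac14|\lambda|\zeta^2\|F\Xi\|^2\le\|F\Xi\|\|FY\|+C\zeta^2\|\Xi\|^2 .
\]
Letting $n\to\infty$ gives the first bound. The other two follow from \eqref{IMS} with $F=1$ and with bounded approximations of $F=\zeta x_j$.
\end{proof}

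In particular $\|e^{c\zeta|x|}I\|\le C$. We define $I_0\varphi=I\varphi\otimes\Omega$.

\begin{proposition}\label{prop:soft}
Let $\epsilon$ be sufficiently small and $\delta_1=\epsilon/3$. If $|w|\le\zeta^{-1}$, $\im w\ge\zeta$ and $z=E-E_\sigma+\zeta^2\lambda+\zeta^4w$, then
\[
\big\|\zeta^4I_0^*(\hat H-z)^{-1}I_0-(L_\zeta-w)^{-1}\big\|\le\frac{C\zeta^{\delta_1}}{(\im w)^2}.
\]
\end{proposition}

\begin{proof}
Let $b=\im z$, so that $\zeta^5\le b\le\zeta^3$. Note that $|z-\zeta^2\lambda|\le C\zeta^3$. For unit vectors $\varphi,\varphi'\in\NN_\lambda$ let
\[
\Phi=I_0\varphi,\qquad\Xi=(\hat H-z)^{-1}I_0\varphi',\qquad\tilde\varphi=I_0^*\Xi .
\]
By Lemma \ref{lem:decay},
\begin{equation}\label{weights}
\|\Phi\|_++\zeta\|x_j\Phi\|_+\le C,\qquad\|\Xi\|_++\zeta\|x_j\Xi\|_+\le C/b .
\end{equation}
We start from the identity
\begin{equation}\label{start}
\inn{\varphi,\varphi'}=\inn{\Phi,(\hat H-z)\Xi}=\inn{I\varphi,(\sH-z)I\tilde\varphi}+\inn{W\Phi,\Xi},
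\end{equation}
and we express the last term through $\tilde\varphi$.

\emph{Step 1: pull-through.} Let $R(\omega)=(\hat H-z+\omega)^{-1}$. The soft annihilation operators vanish on $I_0\varphi'$. By Theorem \ref{thm:sa} and the commutation relations,
\[
a(k)\Xi=-R(|k|)\,g(k)\cdot(v+A^<(x))e^{-ik\cdot x}\,\Xi,\qquad\tau<|k|\le\sigma .
\]
Since $\Phi$ contains no soft photons,
\[
W\Phi=\tfrac12\Big(\int^<|g|^2\Big)\Phi+\int^<a^*(k)\,g(k)\cdot\big(v+\tfrac12A^<(x)\big)e^{-ik\cdot x}\Phi\,dk .
\]
Therefore
\begin{align}
\inn{W\Phi,\Xi}={}&\tfrac12\Big(\int^<|g|^2\Big)\inn{\varphi,\tilde\varphi}\label{pull}\\
&-\int^<\big\langle g\cdot(v+\tfrac12A^<)e^{-ik\cdot x}\Phi,\ R(|k|)\,g\cdot(v+A^<)e^{-ik\cdot x}\Xi\big\rangle\,dk .\nonumber
\end{align}

\emph{Step 2: dipole approximation.} The resolvent is large, but its integral over $\omega$ is not. By the spectral theorem and $b\ge\zeta^5$,
\begin{equation}\label{intR}
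\int_0^\sigma|R(\omega)|\,d\omega\le O_\epsilon(1)\,M^{-1}.
\end{equation}
For a vector valued function $y(\omega)$ let $n(y)=\|y(0)\|_-+\sigma\sup_{\omega\le\sigma}\|\partial_\omega y\|_-$. Write $y(\omega)$ as $y(0)$ plus the integral of its derivative, and apply Minkowski's inequality and \eqref{intR}. This shows that $|R(\omega)|^{1/2}y(\omega)$ has norm $O_\epsilon(n(y))$ in $L^2((0,\sigma),d\omega)$. Hence
\begin{equation}\label{CS}
\int_0^\sigma|\inn{y(\omega),R(\omega)y'(\omega)}|\,d\omega=O_\epsilon\big(n(y)\,n(y')\big).
\end{equation}

Fix the direction and the polarization of $k$, and put $\omega=|k|$. By \eqref{softnorms} and \eqref{weights},
\[
n(\varepsilon\cdot v\Phi)\le C\zeta,\qquad n\big(\varepsilon\cdot(v+\tfrac12A^<)e^{-ik\cdot x}\Phi-\varepsilon\cdot v\Phi\big)\le C\sigma .
\]
The corresponding bounds for $\Xi$ hold with an additional factor $1/b$. The radial measure in \eqref{pull} is $\kappa^2\omega\,d\omega$, and $\omega\le\sigma$. So by \eqref{CS} we may drop $A^<$ and $e^{-ik\cdot x}$, and replace $\kappa$ by $1$, with an error $O_\epsilon(\zeta^5/b)$. Extending the integration to $\omega\le\tau$ costs $O_\epsilon(\tau\zeta^2/b)$. With \eqref{angular} we arrive at
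\begin{equation}\label{dip}
\inn{W\Phi,\Xi}=\frac{\alpha\sigma^2}{2\pi}\inn{\varphi,\tilde\varphi}-\frac{2\alpha}{3\pi}\sum_j\inn{v_j\Phi,F(\hat H-z)v_j\Xi}+O_\epsilon(\zeta^{9/2}/b),
\end{equation}
where
\[
F(s)=\int_0^\sigma\frac{\omega\,d\omega}{s+\omega}=\sigma-s\log(s+\sigma)+s\log s .
\]

\emph{Step 3: removing the interaction from $F$.} For $\re s\ge-C\zeta^2$ and $\im s\le-\zeta^5$ we have $|F'(s)|\le C\ell$. If in addition $|s|\ge2\sigma$, then $|F'(s)|\le C\sigma^2/|s|^2$. Hence
\[
\{F(\hat H-z)-F(\hat H-z_1)\}=O_\epsilon(|z-z_1|)=O_\epsilon(\zeta^{7/3}).
\]
For $\omega\ge0$ the resolvents of $\hat H$ and of $K_0$ at $z_1-\omega$ satisfy $\{\cdot\}\le C\zeta^{-7/3}$. The resolvent identity and \eqref{softnorms} give
\[
\{F(\hat H-z_1)-F(K_0-z_1)\}\le C\sigma^2\sigma^{3/2}\zeta^{-14/3}=O_\epsilon(\zeta^{7/3}).
\]
So the sum in \eqref{dip} equals
\[
\inn{Y\otimes\Omega,\Xi}+O_\epsilon(\zeta^{13/3}/b),\qquad Y=\sum_jv_jF(\sH-z_1)^*v_jI\varphi .
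\]
As in \eqref{intR} we have $\{F(\sH-z_1)\}=O_\epsilon(\zeta^2)$, and thus $\|Y\|_-=O_\epsilon(\zeta^4)$.

\emph{Step 4: projection onto the level.} Let $y=(\sH-\bar z)^{-1}(1-\sP)Y$. By Proposition \ref{prop:hard}, $\|y\|_+=O_\epsilon(\zeta^2)$. Since $y\perp I\varphi'$,
\[
\inn{(1-\sP)Y\otimes\Omega,\Xi}=\inn{y\otimes\Omega,(K_0-z)\Xi}=-\inn{y\otimes\Omega,W\Xi}=O_\epsilon(\zeta^5/b).
\]
The remaining part is
\[
\inn{\sP Y\otimes\Omega,\Xi}=\sum_j\inn{v_jI\varphi,F(\sH-z_1)v_jI\tilde\varphi}.
\]
We evaluate it by integrating Proposition \ref{prop:response} against $\omega\,d\omega$, using $\|\tilde\varphi\|\le1/b$. Here we may replace $F(D_\zeta-i\zeta^{7/3})$ by $F(D_\zeta-i0)$, since the two differ by $O_\ell(\zeta^{7/3})$ in norm. With $\tilde u$ the function corresponding to $\tilde\varphi$, the result is
\[
\inn{W\Phi,\Xi}=\frac{\alpha\sigma^2}{2\pi m}\inn{\varphi,\tilde\varphi}-\frac{2\alpha}{3\pi m^2}\sum_j\inn{p_ju,F(D_\zeta-i0)p_j\tilde u}+O_\epsilon(\zeta^{13/3}/b).
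\]

\emph{Step 5: cancellation of $\sigma$.} The operator $D_\zeta$ is unitarily equivalent to $\zeta^2D$. For $s$ in the spectrum of $D$,
\[
F(\zeta^2s-i0)=\sigma-\zeta^2s\log\frac\sigma{\zeta^2}+\zeta^2s\log(s-i0)-\zeta^2s\log(1+\zeta^\epsilon s).
\]
The last term is bounded by $C\zeta^{2+\epsilon/3}|s|^{4/3}$. We now fix $\epsilon$ so small that the errors $O_\epsilon(\zeta^{13/3})$ above are $O(\zeta^{4+\delta_1})$. By Lemma \ref{lem:at}(c),
\begin{align*}
\inn{W\Phi,\Xi}={}&\frac{\alpha\sigma^2}{2\pi m}\inn{\varphi,\tilde\varphi}-\frac{2\alpha\sigma\zeta^2}{3\pi m^2}\inn{\varphi,p^2\tilde\varphi}+\frac{\alpha\zeta^4}{3\pi m^2}\log\frac\sigma{\zeta^2}\,\inn{\varphi,(\Delta V)\tilde\varphi}\\
&-\frac{2\alpha\zeta^4}{3\pi m^2}\sum_j\inn{p_j\varphi,D\log(D-i0)p_j\tilde\varphi}+O(\zeta^{4+\delta_1}/b).
\end{align*}
We insert this and the polarized form of \eqref{hard} into \eqref{start}. The first term cancels the term $E-E_\sigma$ in $z$, by Proposition \ref{prop:coeff}. The terms with $\sigma p^2$ cancel each other, and so do the terms with $\log\sigma$. What remains is
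\[
\inn{\varphi,\varphi'}=\zeta^4\inn{\varphi,(L_\zeta-w)\tilde\varphi}+O(\zeta^{\delta_1}/\im w).
\]
Since $\im L_\zeta\le0$, we have $\|(L_\zeta-w)^{-1}\|\le1/\im w$. The proposition follows.
\end{proof}

\section{Main Theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
(i) Let $\tau=0$. In the representation of Section \ref{sec:soft} the vector $J\varphi$ becomes $\varphi_\zeta(x)e^{-ix\cdot\Pf^<}\psi$. By Proposition \ref{prop:coeff} it differs from $\varphi_\zeta\,\psi_\sigma\otimes\Omega$ by $O(\sigma^{1/2})$. The latter differs from $I_0\varphi$ by $O_\ell(\zeta)$, by Proposition \ref{prop:hard}. So Proposition \ref{prop:soft} gives (i), with the exponent $\delta_1$.

(ii) Let $\tilde H=\zeta^{-4}(H_\zeta-E-\zeta^2\lambda)$, $\|\varphi\|=1$ and $\eta=\zeta^{\delta_1/8}$. The functions
\begin{align*}
f_1(a)&=\tfrac1\pi\im\inn{J\varphi,(\tilde H-a-i\eta)^{-1}J\varphi},\\
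f_2(a)&=\tfrac1\pi\im\inn{\varphi,(L_\zeta-a-i\eta)^{-1}\varphi}
\end{align*}
are probability densities on $\R$. For $s\ge0$ they satisfy
\begin{align*}
\int e^{-isa}f_1(a)\,da&=e^{-\eta s}\inn{J\varphi,e^{-is\tilde H}J\varphi},\\
\int e^{-isa}f_2(a)\,da&=e^{-\eta s}\inn{\varphi,e^{-isL_\zeta}\varphi}.
\end{align*}
Let $a_0=\zeta^{-\delta_1/2}$. Since $\|L_\zeta\|\le C\ell$ and $\|\Gamma\|\le C$, we have $f_2(a)\le C/a^2$ for $|a|\ge a_0$. Both densities have total mass one, so (i) gives
\[
\|f_1-f_2\|_{L^1}\le2\int_{|a|\le a_0}|f_1-f_2|+2\int_{|a|>a_0}f_2\le C\zeta^{\delta_1/4}.
\]
Take $s=\zeta^4t\le1/\eta$ and polarize. Both parts of the theorem follow with $\delta=\delta_1/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main0}]
Let $\lambda=\Eat$ and $\tau=\zeta^{5/2}$. By Lemma \ref{lem:rel}(a),
\[
\inf\spec H_\zeta=E_\sigma+\inf\spec\hat H+O(\zeta^5).
\]
Let $\varphi$ be the normalized ground state of $\Hat$. By Proposition \ref{prop:hard}, $I_0\varphi$ is the ground state of $K_0$, and it is separated from the rest of the spectrum by a gap $\tau$. By Lemma \ref{lem:rel}(b), Lemma \ref{lem:pert} applies to the perturbation $W$, with relative size at most $C\sigma^{3/2}/\tau\to0$. So $\inf\spec\hat H$ is an eigenvalue, and its eigenprojection has expectation at least $1/2$ in $I_0\varphi$.

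Write $\inf\spec\hat H=E-E_\sigma+\zeta^2\Eat+\zeta^4a$. By Lemma \ref{lem:rel}(a) and \eqref{hard} we have $|a|\le C\zeta^{-2\epsilon}$. Hence Proposition \ref{prop:soft} applies with $w=a+i\eta$ for $\zeta\le\eta\le1$, and it gives
\[
\frac1{2\eta}\le\zeta^4\im\inn{I_0\varphi,(\hat H-z)^{-1}I_0\varphi}\le\frac1{|L_\zeta-a-i\eta|}+\frac{C\zeta^{\delta_1}}{\eta^2}.
\]
The choice $\eta=4C\zeta^{\delta_1}$ yields $|L_\zeta-a|\le4\eta$. This proves the theorem.
\end{proof}

\appendix

\section{A Result from Analytic Perturbation Theory}

\begin{lemma}\label{lem:pert}
There are numerical constants $b_0,C>0$ with the following property. Let $K\ge0$ be self-adjoint, with simple eigenvalue zero, unit eigenvector $\Phi$, and no spectrum in $(0,\gamma)$. Let $B$ be a form with
\[
b=\|(K+\gamma)^{-1/2}B(K+\gamma)^{-1/2}\|\le b_0 .
\]
Then the sectorial operator $K+B$ has exactly one spectral point $e$ with $\re e\le\gamma/2$. It is a simple eigenvalue with $|e|\le Cb\gamma$. It has an eigenvector $\Phi_B$ with
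\[
\inn{\Phi,\Phi_B}=1,\qquad\|(K+\gamma)^{1/2}(\Phi_B-\Phi)\|\le Cb\gamma^{1/2}.
\]
If $B$ depends analytically on parameters, then so do $e$ and $\Phi_B$.
\end{lemma}

\begin{proof}
If $\re z\le\gamma/2$ and $|z|\ge\gamma/8$, then $\|(K+\gamma)(K-z)^{-1}\|\le8$. So the Neumann series for $(K+B-z)^{-1}$ converges for these $z$, cf.\ \cite[Chapter VII.4]{Ka}. Let $Q_B$ be the Riesz projection for the circle $|z|=\gamma/8$. The series gives
\[
\|(K+\gamma)^{1/2}(Q_B-Q_0)\|\le Cb\gamma^{1/2}.
\]
Hence $Q_B$ has rank one. Set $\Phi_B=Q_B\Phi/\inn{\Phi,Q_B\Phi}$, and note that $e=\inn{\Phi,B\Phi_B}$.
\end{proof}

\section{Elementary Estimates for the Atomic Hamiltonian}

\begin{lemma}\label{lem:at}
Assume Hypothesis \ref{hyp:V}. Let $\lambda<0$ and $\varphi,\varphi'\in\NN_\lambda$.
\begin{enumerate}[(a)]
\item $\|Vf\|\le C\|pf\|$, $|V|\le C|p|$ and $|\hat V(q)|\le C|q|^{-2}$. The potential $V$ is in the Kato class, the negative spectrum of $\Hat$ is discrete, and $\Eat$ is a simple negative eigenvalue.
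\item $|\hat\varphi(p)|\le C(1+|p|)^{-4}$.
\item $\inn{p_j\varphi,|D|^{4/3}p_j\varphi}<\infty$, and $\sum_j\inn{p_j\varphi,Dp_j\varphi'}=\frac12\inn{\varphi,(\Delta V)\varphi'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two bounds are the inequalities of Hardy and Kato, integrated against $|\varrho|$, and the third is immediate. We have $V(x)\sim-\varrho(\R^3)/|x|$ at infinity. The remaining statements are then standard \cite{RS}.

(b) The eigenfunction lies in $H^2$ and decays exponentially \cite{RS}, so $\hat\varphi\in L^1\cap L^\infty$. The eigenvalue equation gives
\[
|\hat\varphi|\le C(1+p^2)^{-1}\,\big(|p|^{-2}*|\hat\varphi|\big).
\]
Thus $|\hat\varphi|\le C(1+|p|)^{-2}$. Suppose that $|\hat\varphi|\le C(1+|p|)^{-n}$. Splitting the convolution integral at $|p-p'|=|p|/2$ bounds it by $C(|p|^{-2}+|p|^{1-n})$ for $|p|\ge1$. We use this with $n=2$ and then with $n=3$.

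(c) By (b) we have $p_j\varphi\in H^{4/3}$. Since $D^2\le C(1+p^2)^2$, operator monotonicity gives $|D|^{4/3}\le C(1+p^2)^{4/3}$, which proves the first claim. For the second claim use $D\varphi=0$ and symmetrize as in \eqref{symm}. This gives
\[
\inn{p_j\varphi,Dp_j\varphi}=-\frac12\iint\overline{\hat\varphi(p)}\,\hat V(p-p')\hat\varphi(p')(p_j-p_j')^2\,dp\,dp' .
\]
Sum over $j$ and polarize.
\end{proof}

\end{document}
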